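\documentclass[12pt]{amsart}
\usepackage{amsmath, amssymb, hyperref}
\usepackage[margin=1.25in,centering,letterpaper]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ssm}{\smallsetminus}

\title{Whitehead doubles and the AJ conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We disprove the AJ conjecture, according to which the minimal recurrence for the colored Jones polynomials of a knot specializes at $q=1$ to its $A$-polynomial. The counterexamples are infinitely many Whitehead doubles of connected sums of torus knots, including the untwisted doubles of the granny knot. At $q=1$ every recurrence for such a knot is divisible by $L-M^{\pm4}$, while the $A$-polynomial is not, so the conjecture fails even if multiplicities are ignored. We control the $A$-polynomial using the fact that the Seifert fiber of a torus knot exterior is central in its fundamental group, and we find the extra factor in the residues of a $q$-series.
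\end{abstract}

\maketitle

\section{Introduction}

The colored Jones polynomials $J_K(n) \in \Z[v^{\pm1}]$ of a knot $K\subset S^3$ satisfy a linear recurrence in $n$, by a theorem of Garoufalidis and L\^e \cite{gl-holonomic}, but this recurrence is usually very difficult to find. We say that a nonzero polynomial
\[ \alpha = \sum_{r\geq 0} p_r(v,M)L^r, \qquad p_r \in \Z[v^{\pm1},M^{\pm1}], \]
is a \emph{recurrence} for $K$ if $\sum_r p_r(v,v^n)J_K(n+r)=0$ for all sufficiently large $n$. Its \emph{classical limit} is $\bar\alpha(L,M) = \sum_r p_r(1,M)L^r$. Up to units there is a unique recurrence $\alpha_K$ of least order whose coefficients have no common factor. It is expected to determine the $A$-polynomial $A_K(L,M)$ of \cite{ccgls}, which records the peripheral eigenvalues of $SL(2,\C)$ representations of the knot group.

\begin{conjecture}[The AJ conjecture \cite{garoufalidis}] \label{conj:aj}
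For every knot $K \subset S^3$, the polynomials $\bar\alpha_K(L,M)$ and $A_K(L,M)$ agree up to multiplication by a nonzero rational function of $M$.
\end{conjecture}

This conjecture grew out of work of Frohman, Gelca, and LoFaro \cite{fgl}, and it also arises in complex Chern--Simons theory \cite{gukov}. It is known for torus knots \cite{hikami,tran}, for many two-bridge and pretzel knots \cite{le,le-tran,le-zhang}, and for many cables of torus knots \cite{ruppe-zhang}; see \cite{detcherry-garoufalidis} for an approach to arbitrary knots. Closest to the present paper is the work of Zhang \cite{zhang} on connected sums of two torus knots of the same sign. He found that $\bar\alpha_K$ can have repeated factors, so that the conjecture should be read without multiplicities, and he verified it for these knots in that form.

In this paper we show that the conjecture is false in that form as well. To our knowledge, the examples below are the first knots which admit a factor of the following kind.

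\begin{definition} \label{def:spurious}
An irreducible polynomial in $\C[L,M^{\pm1}]$ of positive degree in $L$ is a \emph{spurious factor} for $K$ if it divides the classical limit of every recurrence for $K$, but does not divide $A_K$.
\end{definition}

Our examples are the twisted Whitehead doubles
\[ K = W^\tau_\epsilon(T_{a,b}\#T_{c,d}), \qquad a,b,c,d\geq 2, \]
where $\tau\in\Z$ is the framing of the companion and $\epsilon=\pm1$ labels the two possible clasps.

\begin{theorem}[Theorem~\ref{thm:spurious}] \label{thm:main}
If $\tau < ab+cd$, then $L-M^{4\epsilon}$ is a spurious factor for $W^\tau_\epsilon(T_{a,b}\#T_{c,d})$. In particular, Conjecture~\ref{conj:aj} fails for infinitely many knots, even if multiplicities are ignored.
\end{theorem}

For a concrete example, one can take either untwisted Whitehead double of the granny knot $T_{2,3}\#T_{2,3}$. Since the theorem concerns every recurrence, it also disproves the geometric version of the conjecture in \cite{garoufalidis}, which compares the characteristic and deformation varieties of $K$.

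Our starting point is the argument which Sivek and Zentner \cite[\S2]{sz}, following Motegi \cite{motegi}, use to produce graph manifolds whose $SU(2)$ representations are all abelian. It rests on two facts: the Seifert fiber of a torus knot exterior is central, so it is sent to $\pm I$ by any non-abelian representation; and a meridian normally generates a knot group, so sending it to $\pm I$ makes the whole representation central. Gluing fibers to meridians therefore destroys representations. They use this to obstruct Dehn surgeries, and we use it to remove a factor from the $A$-polynomial.

In the exterior of $T_{a,b}\#T_{c,d}$, the fiber of the composing space is glued to the meridians of both torus knot exteriors. The complement of the Whitehead pattern has a curve of representations with $L=M^{\pm4}$ which kill this fiber, and by the second fact none of them extends over the companion (Example~\ref{ex:dihedral}). The first fact lets us account for all of the representations which do extend.

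\begin{theorem}[Theorem~\ref{thm:a-polynomial}] \label{thm:main-a}
Every irreducible factor of the $A$-polynomial of $W^\tau_\epsilon(T_{a,b}\#T_{c,d})$ divides the $A$-polynomial of a twist knot $W^{\tau-r}_\epsilon(U)$, where $r\in\{0,ab,cd,ab+cd\}$. None of these factors has the form $L-\zeta M^{\pm4}$ with $\zeta\in\C^\times$.
\end{theorem}

The first assertion is not essentially new: Schilder \cite{schilder} has described the $A$-polynomials of doubles of graph knots in terms of those of twist knots. We include a short proof. Most of our work goes into showing that the colored Jones polynomials detect the missing curve anyway.

\begin{theorem}[Theorem~\ref{thm:classical-limit}] \label{thm:main-j}
If $\tau<ab+cd$, then every recurrence $\alpha$ for $W^\tau_\epsilon(T_{a,b}\#T_{c,d})$ satisfies $\bar\alpha(M^{4\epsilon},M)=0$.
\end{theorem}

The proof does not require us to find a single recurrence for $K$. We first pass from $J_K(n)$ to a power series $\Phi(x)$ which describes its lowest order terms, in the spirit of the stability results of \cite{gl-nahm}; the degrees of the colored Jones polynomials of Whitehead doubles were studied earlier in \cite{bmt}. This series inherits every recurrence for $K$, and for real $v>1$ it converges. The denominator in the connected sum formula $J_{C_1\#C_2}(k) = J_{C_1}(k)J_{C_2}(k)/[k]$ gives it a geometric progression of poles, whose residues again satisfy every recurrence for $K$. (Residues of $q$-series are used in a similar way to produce new series in \cite{park}.) These residues turn out to be values of classical orthogonal polynomials, and their growth as $v\to1$ produces the factor $L-M^{4\epsilon}$.

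\begin{remark}
Other conventions for Conjecture~\ref{conj:aj} replace $v$ or $L$ by its inverse, or change some signs. Theorem~\ref{thm:main-a} excludes every binomial which could result from $L-M^{4\epsilon}$ in this way. Using the normalized invariants $J_K(n)/[n]$ only changes $\bar\alpha_K$ by a function of $M$. Thus our knots are counterexamples in any of these conventions.
\end{remark}

All of our examples are satellites, and in each of them we only show that $\bar\alpha_K$ has too many factors. Our methods leave the following open.

\begin{question}
Can a hyperbolic knot have a spurious factor? Does every irreducible factor of $A_K$ which involves $L$ divide $\bar\alpha_K$?
\end{question}

\subsection*{Organization}

Section~\ref{sec:representations} studies the representations of our knot groups and proves Theorem~\ref{thm:main-a}. In Section~\ref{sec:jones} we put the colored Jones polynomials of these knots into a convenient form, and in Section~\ref{sec:residues} we construct a second solution to their recurrences. We find the classical limit of this solution in Section~\ref{sec:classical}, where we prove Theorems~\ref{thm:main-j} and \ref{thm:main}.

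Throughout the paper we write $q=v^2$, and $U$ denotes the unknot.

\section{Representations of some Whitehead doubles} \label{sec:representations}

We begin by fixing notation for the knots in question. Let $V\subset S^3$ be an unknotted solid torus with meridian $\mu$ and longitude $\ell$, and let $P_{+1},P_{-1}\subset V$ be the two Whitehead patterns, which are mirror images of each other. (We will specify which is which in \eqref{eq:habiro}.) Then $X = V\ssm N(P_\epsilon)$ is the exterior of a Whitehead link. Given a knot $C$ with meridian $\mu_C$ and longitude $\lambda_C$, we define $W^\tau_\epsilon(C)$ to be the image of $P_\epsilon$ under an identification of $V$ with $N(C)$ in which
\[ \mu = \mu_C, \qquad \ell = \mu_C^\tau\lambda_C. \]
For any $C$ and $\tau$, the meridian $\mu_K$ and longitude $\lambda_K$ of $K=W^\tau_\epsilon(C)$ are the same curves in $\partial X$. The group $H_1(X)\cong\Z^2$ has basis $[\mu_K],[\ell]$, and both $\mu$ and $\lambda_K$ are nullhomologous in $X$.

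For any knot $K$, let $E(K)\subset(\C^\times)^2$ be the set of pairs $(L,M)$ for which there is a representation $\rho:\pi_1(S^3\ssm K)\to SL(2,\C)$ with
\[ \rho(\lambda_K) = \begin{pmatrix} L & * \\ 0 & L^{-1}\end{pmatrix}, \qquad \rho(\mu_K) = \begin{pmatrix} M & * \\ 0 & M^{-1}\end{pmatrix}. \]
The Zariski closure of $E(K)$ has dimension one, and $A_K$ is the reduced polynomial which defines the union of its one-dimensional components \cite{ccgls}. We include the factor $L-1$ coming from abelian representations.

\begin{theorem} \label{thm:a-polynomial}
Let $K=W^\tau_\epsilon(T_{a,b}\#T_{c,d})$, where $\tau$ is any integer. Every irreducible factor of $A_K$ divides the $A$-polynomial of $W^{\tau-r}_\epsilon(U)$ for some $r\in\{0,ab,cd,ab+cd\}$. None of these factors has the form $L-\zeta M^{\pm4}$ with $\zeta\in\C^\times$.
\end{theorem}

\begin{proof}
Proposition~\ref{prop:descend} below says that $E(K)$ lies in the union of the sets $E(W^{\tau-r}_\epsilon(U))$. Each curve in the closure of $E(K)$ is therefore a component of the closure of one of these sets, which is the first assertion. The second then follows from Lemma~\ref{lem:twist}.
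\end{proof}

\begin{lemma} \label{lem:fiber}
Let $C=T_{a,b}\#T_{c,d}$. For every $\rho:\pi_1(S^3\ssm C)\to SL(2,\C)$ there is some $r\in\{0,ab,cd,ab+cd\}$ such that $\rho(\mu_C^r\lambda_C)=\pm I$.
\end{lemma}

\begin{proof}
The group of $C$ is the amalgam of the torus knot groups $G_1$ and $G_2$ over their common meridian $\mu_C$. We have $\lambda_C=\lambda_1\lambda_2$, where the longitudes $\lambda_i\in G_i$ commute with $\mu_C$.

The Seifert fiber $\mu_C^{ab}\lambda_1$ is central in $G_1$. If its image is not $\pm I$, then the centralizer of this image in $SL(2,\C)$ is abelian, so $\rho(G_1)$ is abelian and hence $\rho(\lambda_1)=I$. In either case we have $\rho(\mu_C^{r_1}\lambda_1)=\pm I$ for some $r_1\in\{0,ab\}$. Likewise $\rho(\mu_C^{r_2}\lambda_2)=\pm I$ for some $r_2\in\{0,cd\}$, and we take $r=r_1+r_2$.
\end{proof}

\begin{proposition} \label{prop:descend}
If $(L,M)\in E(K)$, where $K=W^\tau_\epsilon(T_{a,b}\#T_{c,d})$, then $(L,M)\in E(W^{\tau-r}_\epsilon(U))$ for some $r\in\{0,ab,cd,ab+cd\}$.
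\end{proposition}

\begin{proof}
Let $\rho$ be a representation which realizes $(L,M)$. Applying Lemma~\ref{lem:fiber} on the exterior of the companion, we find $r$ such that $\rho(\mu^{r-\tau}\ell)=\pm I$.

As in \cite[\S4]{sz}, we correct the sign using a central character. Define $\chi:\pi_1(X)\to H_1(X)\to\{\pm1\}$ by $\chi(\ell)=-1$ and $\chi(\mu_K)=1$, so that $\chi(\mu)=\chi(\lambda_K)=1$. The representations $\rho|_{\pi_1(X)}$ and $\chi\cdot\rho|_{\pi_1(X)}$ agree on $\mu_K$ and $\lambda_K$, and one of them sends $\mu^{r-\tau}\ell$ to $I$. That one descends to the Dehn filling of $X$ along $\mu^{r-\tau}\ell$, which is the exterior of $W^{\tau-r}_\epsilon(U)$.
\end{proof}

\begin{lemma} \label{lem:twist}
If $K'=W^t_\epsilon(U)$ for some $t\in\Z$, then $A_{K'}$ has no factor of the form $L-\zeta M^{\pm4}$ with $\zeta\in\C^\times$.
\end{lemma}

\begin{proof}
If $K'$ is the unknot or a trefoil, then up to units $A_{K'}$ is $L-1$ or $(L-1)(L+M^{\pm6})$. Otherwise $K'$ is a hyperbolic twist knot, and Hoste and Shanahan \cite{hoste-shanahan} proved that $A_{K'}/(L-1)$ is irreducible; we only need irreducibility over $\Q$. If this polynomial were divisible by $L-\zeta M^{k}$, it would be the product of the Galois conjugates of this binomial. The trace of $\lambda_{K'}\mu_{K'}^{-k}$ would then be constant on every curve of characters which contributes to it. But a curve through a discrete, faithful character contributes to it, and on such a curve no nontrivial peripheral element has constant trace \cite[Proposition~1.1.1]{cgls}.
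\end{proof}

The following example is not needed for the proofs, but it shows what has been lost by gluing in the companion.

\begin{example} \label{ex:dihedral}
Up to mirroring and choices of orientation, we have
\[ \pi_1(X) = \langle \mu_K,\ell \mid \mu_Kw=w\mu_K\rangle, \qquad w = \ell\mu_K\ell^{-1}\mu_K^{-1}\ell^{-1}\mu_K\ell. \]
Here $\lambda_K=w\mu_K^{-1}$, and exchanging $\mu_K$ with $\ell$ in this word gives $\mu$. Let $\rho(\mu_K)$ be diagonal and let $\rho(\ell)$ be antidiagonal. Then $\rho(w)=\rho(\mu_K)^{-3}$, so $\rho$ is a representation, with
\[ \rho(\lambda_K)=\rho(\mu_K)^{-4}, \qquad \rho(\mu)=I. \]
It does not extend over the exterior of any companion $C$, because $\mu$ normally generates $\pi_1(S^3\ssm C)$ and yet $\rho(\ell)\neq I$.
\end{example}

\section{Colored Jones polynomials of the doubles} \label{sec:jones}

In this section we rewrite known formulas for the colored Jones polynomials so as to display their lowest order terms. We use the notation
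\[ \{n\}=v^n-v^{-n}, \qquad [n]=\{n\}/\{1\}, \qquad \{n\}_k=\{n\}\{n-1\}\cdots\{n-k+1\}, \]
with $\{n\}!=\{n\}_n$, as well as
\[ (z;q)_k=(1-z)(1-zq)\cdots(1-zq^{k-1}), \qquad (q)_k=(q;q)_k. \]
The color $n$ refers to the $n$-dimensional representation of $U_q(\mathfrak{sl}_2)$, and links have framing zero unless we say otherwise. Thus $J_U(n)=[n]$, the Hopf link with colors $k$ and $m$ has invariant $[km]$, and adding $1$ to the framing of a component of color $k$ multiplies the invariant by $q^{(k^2-1)/4}$.

Habiro \cite{habiro-simple}, \cite[\S14]{habiro} computed the invariants of the Whitehead link. If $P_\epsilon$ has color $n$ and the core of $S^3\ssm V$ has color $m$, then the invariant is
\begin{equation} \label{eq:habiro}
\frac{1}{\{1\}}\sum_{l=0}^{n-1} w_l\,\frac{\{l\}!}{\{2l+1\}!}\,\{n+l\}_{2l+1}\{m+l\}_{2l+1}, \qquad w_l=(-\epsilon)^lv^{\epsilon l(l+3)/2}.
\end{equation}
The two values of $\epsilon$ are exchanged by $v\mapsto v^{-1}$, and we take \eqref{eq:habiro} as our labeling of the two clasps.

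\begin{lemma} \label{lem:satellite}
For any knot $C$, the double $K=W^\tau_\epsilon(C)$ satisfies
\[ J_K(n)=\sum_{j=0}^{n-1}\gamma(n,j)\,q^{\tau j(j+1)}J_C(2j+1), \]
where
\[ \gamma(n,j)=\sum_{l=j}^{n-1}(-1)^{l-j}w_l\,\frac{\{l\}!\,\{n+l\}_{2l+1}}{\{l-j\}!\,\{l+j+1\}!}. \]
\end{lemma}

\begin{proof}
By the satellite formula \cite{morton-strickland}, there are finitely many coefficients $g_k$, depending only on the pattern and on $n$, with the following property: replacing a component of a framed, colored link by its satellite with color $n$ has the same effect as coloring it by $k$, multiplying by $g_k$, and summing over $k\geq1$. Applying this to the Hopf link, we see that \eqref{eq:habiro} is equal to $\sum_kg_k[km]$ for all $m\geq1$. The $q$-binomial theorem gives
\[ \{m+l\}_{2l+1}=\sum_{j=0}^l(-1)^{l-j}\frac{\{2l+1\}!}{\{l-j\}!\,\{l+j+1\}!}\,\{(2j+1)m\}, \]
and the functions $m\mapsto[km]$ are linearly independent. Thus $g_{2j+1}=\gamma(n,j)$ for $0\leq j<n$, and the remaining $g_k$ vanish. We now apply the satellite formula to $C$ with framing $\tau$.
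\end{proof}

From here on we let $C=T_{a,b}\#T_{c,d}$ and $K=W^\tau_\epsilon(C)$, and we assume that $\tau<ab+cd$. We set
\[ N=ab+cd-\tau\geq1, \qquad \kappa=2N-1\geq1. \]

\begin{lemma} \label{lem:companion}
There are power series $\eta$ and $\eta_0,\eta_1,\dots$ in $1+q\Z[[q]]$ such that $\eta_j\equiv\eta\pmod{q^{(j+1)^2}}$ and
\[ q^{\tau j(j+1)}J_C(2j+1)=\frac{q^{\,j-Nj(j+1)}\,\eta_j}{1-q^{2j+1}}. \]
\end{lemma}

\begin{proof}
Morton's formula \cite{morton} for the colored Jones polynomials of a torus knot reads
\[ J_{T_{a,b}}(2j+1)=\frac{q^{-abj(j+1)}\theta_j}{1-q}, \qquad \theta_j=\sum_{r=-j}^{j}\left(q^{abr^2+(a-b)r}-q^{abr^2+(a+b)r+1}\right). \]
Since $ab-a-b\geq1$, both exponents in the $r$th summand are at least $r^2$. So $\theta_j\in1+q\Z[q]$, and the $\theta_j$ converge to a power series which agrees with $\theta_j$ modulo $q^{(j+1)^2}$. The same is true of the corresponding polynomials $\theta'_j$ for $T_{c,d}$. Now
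\[ J_C(k)=\frac{J_{T_{a,b}}(k)\,J_{T_{c,d}}(k)}{[k]}, \qquad [2j+1]=q^{-j}\,\frac{1-q^{2j+1}}{1-q}, \]
so we can take $\eta_j=\theta_j\theta'_j/(1-q)$ and $\eta=\lim\eta_j$.
\end{proof}

In order to combine these lemmas, we define
\begin{align*}
H(x)&=v^3x^{-2N}(1-x), & B_s(x)&=(-1)^sq^{s(s-1)/2} && \text{if } \epsilon=+1,\\
H(x)&=-vx^{-2N-1}(1-x), & B_s(x)&=x^s && \text{if } \epsilon=-1,
\end{align*}
and we write $H_r(x)=H(x)H(qx)\cdots H(q^{r-1}x)$, with $H_0=1$. For each $i\geq0$ we define a rational function
\begin{equation} \label{eq:F}
F_i(x)=\frac{(-1)^i\,x^{\kappa i}\,q^{-\kappa i(i+1)/2-i}}{1-x^2q^{-2i-1}}\ \sum_{s=0}^i\frac{B_s(x)\,(x^2q^{-s-i};q)_i}{(q)_s\,(q)_{i-s}\,(xq^{-s};q)_s}.
\end{equation}

\begin{proposition} \label{prop:jones}
For all $n\geq1$ we have $J_K(n)=H_{n-1}(q)\,G(n)$, where
\[ G(n)=\sum_{i=0}^{n-1}\eta_{n-1-i}\,F_i(q^n). \]
\end{proposition}

\begin{proof}
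Suppose first that $\epsilon=+1$. We substitute
\[ \{l\}!=(-1)^lv^{-l(l+1)/2}(q)_l, \qquad \{n+l\}_{2l+1}=-v^{-n(2l+1)}\frac{(q)_{n+l}}{(q)_{n-l-1}} \]
into Lemma~\ref{lem:satellite}, and then apply Lemma~\ref{lem:companion}. The result is
\begin{equation} \label{eq:double-sum}
J_K(n)=\sum_{0\leq j\leq l\leq n-1}\frac{(-1)^{l+j}\,v^{e}\,\eta_j}{1-q^{2j+1}}\cdot\frac{(q)_l\,(q)_{n+l}}{(q)_{n-l-1}\,(q)_{l-j}\,(q)_{l+j+1}},
\end{equation}
where $e=l^2+3l+1-n(2l+1)+2j-\kappa j(j+1)$.

We put $j=n-1-i$ and $l=n-1-s$, so that $0\leq s\leq i\leq n-1$. Then $(-1)^{l+j}=(-1)^{i+s}$ and
\[ e=3(n-1)-2Nn(n-1)+s(s-1)+\kappa\big(2ni-i(i+1)\big)-2i. \]
Writing $x=q^n$, we also have $1-q^{2j+1}=1-x^2q^{-2i-1}$ and
\[ (q)_l=\frac{(q)_{n-1}}{(xq^{-s};q)_s}, \qquad \frac{(q)_{n+l}}{(q)_{l+j+1}}=(x^2q^{-s-i};q)_i. \]
Since $H_{n-1}(q)=v^{3(n-1)}q^{-Nn(n-1)}(q)_{n-1}$, this turns \eqref{eq:double-sum} into the desired formula.

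Changing $\epsilon$ from $+1$ to $-1$ multiplies $w_l$, and hence each term of \eqref{eq:double-sum}, by
\[ (-1)^lq^{-l(l+3)/2}=\left((-1)^{n-1}q^{-(n-1)(n+2)/2}\right)\cdot\left((-1)^sq^{-s(s-1)/2}x^s\right). \]
The two factors on the right are exactly the changes in $H_{n-1}(q)$ and in $B_s(x)$.
\end{proof}

\section{Recurrences and residues} \label{sec:residues}

We now show that every recurrence for $K$ has a second solution, which is indexed by half-integers and does not depend on the companion. For $0\leq t\leq i$ we let
\begin{equation} \label{eq:u}
T_{i,t}(v)=\frac{(q^{-i};q)_t\,(q^{i+1};q)_t\,(v;q)_t}{(q)_t^2}\,q^t, \qquad u_i(v)=\sum_{t=0}^iT_{i,t}(v).
\end{equation}
Throughout this section $\alpha=\sum_rp_r(v,M)L^r$ is a fixed recurrence for $K$.

\begin{theorem} \label{thm:second-solution}
For all integers $i\geq0$ and all positive real numbers $v\neq1$, we have
\[ \sum_rp_r(v,v^{i+1/2})\,u_{i+r}(v^\epsilon)=0. \]
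\end{theorem}

The proof has two steps. We first transfer $\alpha$ to a formal power series, working $v$-adically, and then we take $v>1$ to be real and study this series analytically.

\subsection{The stable series}

The function $F_i$ is regular at $x=0$ and divisible by $x^i$, so we can define
\[ \Phi(x)=\sum_{i=0}^\infty F_i(x)\in\Q(q)[[x]]. \]
Let $\Phi_D$ be the sum of the terms of $\Phi$ of degree less than $D$. In this subsection we view rational functions of $v$ as elements of $\Q((v))$, and the \emph{order} of such an element is its $v$-adic valuation.

\begin{lemma} \label{lem:stable}
For each $D\geq1$ there is a constant $c_D$ such that $G(n)-\eta\,\Phi_D(q^n)$ has order at least $2Dn-c_D$ for all sufficiently large $n$.
\end{lemma}

\begin{proof}
Suppose that $0\leq i\leq n-1$ and $n\geq2$, and put $x=q^n$ in \eqref{eq:F}. The factor $1-x^2q^{-2i-1}$ and all of the Pochhammer symbols become units in $\Z[[q]]$, and $B_s(q^n)$ lies in $\Z[q]$. So the order of $F_i(q^n)$ is at least
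\[ \kappa i(2n-i-1)-2i\geq i(n-2). \]
In particular, the terms of $G(n)$ with $i\geq2D$ have order at least $2D(n-2)$. The corresponding $F_i$ do not contribute to $\Phi_D$.

There are only finitely many terms with $i<2D$. In each of them, replacing $\eta_{n-1-i}$ by $\eta$ introduces an error of order at least $2(n-i)^2$, by Lemma~\ref{lem:companion}. The difference between $F_i(x)$ and its Taylor polynomial of degree less than $D$ is $x^D$ times a fixed element of $\Q(q)[x]$, divided by a fixed product of binomials $1-xq^{-k}$ and $1-x^2q^{-k}$. For large $n$ these binomials are units at $x=q^n$, so this difference has order at least $2Dn$ minus a constant.
\end{proof}

\begin{proposition} \label{prop:formal}
In $\Q(v)((M))$ we have
\begin{equation} \label{eq:phi-recurrence}
\sum_rp_r(v,M)\,H_r(M^2)\,\Phi(q^rM^2)=0.
\end{equation}
\end{proposition}

\begin{proof}
Write $\tilde p_r(M)=p_r(v,M)H_r(M^2)$, and choose $k_0$ so that each of these Laurent polynomials involves only powers $M^k$ with $k\geq-k_0$. We have $H_{n+r-1}(q)=H_{n-1}(q)H_r(q^n)$ and $H_{n-1}(q)\neq0$, so Proposition~\ref{prop:jones} implies that
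\begin{equation} \label{eq:g-recurrence}
\sum_r\tilde p_r(v^n)\,G(n+r)=0
\end{equation}
for all large $n$.

Suppose that the left side of \eqref{eq:phi-recurrence} is nonzero, with lowest order term $y(v)M^m$, and take $D\geq1$ such that $2D-k_0>m$. Then the Laurent polynomial
\[ \Psi(M)=\sum_r\tilde p_r(M)\,\Phi_D(q^rM^2) \]
has the same lowest order term. Since $\eta$ is a unit, it follows that for large $n$ the order of $\eta\,\Psi(v^n)$ is exactly $mn$ plus the order of $y$. On the other hand, \eqref{eq:g-recurrence} and Lemma~\ref{lem:stable} say that this order is at least $(2D-k_0)n$ minus a constant. These statements are incompatible as $n\to\infty$.
\end{proof}

\subsection{Poles of the stable series}

The coefficients of $\Phi$ have poles only when $q$ is zero or a root of unity, so \eqref{eq:phi-recurrence} remains true if we specialize $v$ to a real number $v>1$. We fix such a number, and let
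\[ Z=\{q^k\mid k\geq1\}\cup\{\pm q^{i+1/2}\mid i\geq0\}. \]
This is a closed, discrete subset of $\C$ which does not contain $0$.

\begin{lemma} \label{lem:converge}
The series $\sum_iF_i(x)$ converges to a holomorphic function on $\C\ssm Z$, whose Taylor series at $0$ is $\Phi$. If we also call this function $\Phi$, then $\Phi-F_i$ extends holomorphically across $x=q^{i+1/2}$.
\end{lemma}

\begin{proof}
We bound the factors of \eqref{eq:F} on a compact set $\Omega\subset\C\ssm Z$, uniformly in $i$ and $s$. First,
\[ |(x^2q^{-s-i};q)_i|\leq\prod_{k=1}^\infty(1+|x|^2q^{-k}) \]
is bounded above. Next, $|(xq^{-s};q)_s|=\prod_{k=1}^s|1-xq^{-k}|$ is bounded away from zero, because the infinite product converges uniformly on $\Omega$ and none of its factors vanishes there. The numbers $|1-x^2q^{-2i-1}|$ are bounded away from zero as well. Finally we have
\[ |(q)_k|\geq q^{k(k+1)/2}\prod_{m=1}^\infty(1-q^{-m}), \]
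so $1/|(q)_{i-s}|$ and $|B_s(x)/(q)_s|$ are bounded above. Thus there is a constant $c_\Omega$ such that
\[ |F_i(x)|\leq c_\Omega\,(i+1)\,|x|^{\kappa i}\,q^{-\kappa i(i+1)/2} \]
on $\Omega$, and the series converges uniformly there. Its Taylor series at $0$ can therefore be computed term by term. The same estimates hold on a small disk around $q^{i+1/2}$ for all terms other than $F_i$.
\end{proof}

Lemma~\ref{lem:converge} tells us that the limit
\[ R_i=\lim_{x\to q^{i+1/2}}(1-x^2q^{-2i-1})\,\Phi(x) \]
exists, and that only $F_i$ contributes to it.

\begin{lemma} \label{lem:residue}
We have $H_i(v)R_i=u_i(v^\epsilon)$ for all $i\geq0$.
\end{lemma}

\begin{proof}
Suppose first that $\epsilon=+1$, and write $t=i-s$ in \eqref{eq:F}. At $x=q^{i+1/2}$ we have
\[ (x^2q^{-s-i};q)_i=\frac{(q)_{i+t}}{(q)_t}, \qquad (xq^{-s};q)_s=\frac{(v;q)_i}{(v;q)_t}, \]
and so
\[ R_i=\frac{q^{\kappa i^2/2-i}}{(v;q)_i}\sum_{t=0}^i(-1)^tq^{(i-t)(i-t-1)/2}\,\frac{(q)_{i+t}\,(v;q)_t}{(q)_{i-t}\,(q)_t^2}. \]
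We multiply this by $H_i(v)=v^{3i}q^{-Ni^2}(v;q)_i$. The parameter $N$ cancels, leaving
\[ H_i(v)R_i=\sum_{t=0}^i(-1)^tq^{-it+t(t+1)/2}\,\frac{(q)_{i+t}\,(v;q)_t}{(q)_{i-t}\,(q)_t^2}. \]
The $t$th summand is $T_{i,t}(v)$, because
\[ (q^{-i};q)_t=(-1)^tq^{-it+t(t-1)/2}\frac{(q)_i}{(q)_{i-t}}, \qquad (q^{i+1};q)_t=\frac{(q)_{i+t}}{(q)_i}. \]

Changing $\epsilon$ from $+1$ to $-1$ multiplies $H_i(v)$ by $(-1)^iq^{-i^2/2-i}$, and it multiplies $B_s(q^{i+1/2})$ by $(-1)^sq^{si+s-s^2/2}$. The $t$th summand therefore becomes $(-1)^tq^{-t^2/2-t}\,T_{i,t}(v)$. This is equal to $T_{i,t}(v^{-1})$, as we see by applying the identity
\[ (z^{-1};q^{-1})_t=(-1)^tz^{-t}q^{-t(t-1)/2}(z;q)_t \]
to each Pochhammer symbol in \eqref{eq:u}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:second-solution}]
Suppose that $v>1$. By Lemma~\ref{lem:converge}, the left side of \eqref{eq:phi-recurrence} is a holomorphic function of $M$ on the complement of a closed, discrete subset of $\C$. Its Laurent series at $M=0$ vanishes by Proposition~\ref{prop:formal}, so it is identically zero.

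We multiply it by $1-M^4q^{-2i-1}$ and let $M\to v^{i+1/2}$. If $x=q^rM^2$ then this factor is equal to $1-x^2q^{-2(i+r)-1}$, so we obtain
\[ \sum_rp_r(v,v^{i+1/2})\,H_r(q^{i+1/2})\,R_{i+r}=0. \]
Now $H_i(v)H_r(q^{i+1/2})=H_{i+r}(v)$, so multiplying by $H_i(v)$ and applying Lemma~\ref{lem:residue} gives the desired identity for all $v>1$. For fixed $i$ this is an identity between rational functions of $v^{1/2}$, so it holds for $0<v<1$ as well.
\end{proof}

\begin{remark}
The poles at $x=q^{i+1/2}$ come from the denominator $[k]$ in the connected sum formula, at the formal value $k=2j+1=0$. They are absent if the companion is a single torus knot. Informally, $v^k$ plays the role of the eigenvalue of $\mu_C$, so these poles occur where that eigenvalue is $1$, just as in Example~\ref{ex:dihedral}.
\end{remark}

\section{The classical limit} \label{sec:classical}

It remains to determine how the sequence $u_i(v)$ grows when $v\to1$ and $v^{i+1/2}$ is held fixed. We will use two of its properties: a three-term recurrence, which allows two possible growth rates, and a lower bound which rules out one of them.

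The number $u_i(v)$ is the value at $z=v$ of the polynomial
\[ {}_3\phi_2\left(\begin{matrix}q^{-i},\,q^{i+1},\,z\\ q,\,0\end{matrix};\,q,\,q\right), \]
which is the big $q$-Jacobi polynomial of degree $i$ with parameters $(1,1,0)$. The three-term recurrence for these polynomials \cite[(14.5.3)]{kls} is an identity of rational functions. For $i\geq1$ it says that
\begin{equation} \label{eq:three-term}
(v-1)u_i=a_i(u_{i+1}-u_i)-c_i(u_i-u_{i-1}),
\end{equation}
where
\[ a_i=\frac{1-q^{i+1}}{(1-q^{2i+1})(1+q^{i+1})}, \qquad c_i=\frac{q^{2i+1}(1-q^i)}{(1-q^{2i+1})(1+q^i)}. \]

\begin{lemma} \label{lem:lower-bound}
If $v>1$, then $u_i(v)>0$ and
\[ \frac{u_{i+1}(v)}{u_i(v)}\geq\frac{q^i-1}{1+v} \]
for all $i\geq0$.
\end{lemma}

\begin{proof}
For $0\leq t\leq i$ the symbol $(q^{-i};q)_t$ is positive, while $(q^{i+1};q)_t$ and $(v;q)_t$ both have sign $(-1)^t$. Thus every $T_{i,t}$ is positive. We compute from \eqref{eq:u} that
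\[ \frac{T_{i+1,t+1}}{T_{i,t}}=\frac{q^{i+t+1}-1}{q^i(q^{t+1}-1)}\cdot\frac{v^{2t+1}-1}{v^{2t+2}-1}\cdot(q^{i+t+2}-1). \]
The three factors on the right are at least $1$, $\frac{1}{1+v}$, and $q^i-1$ respectively, and the lemma follows by summing over $t$.
\end{proof}

\begin{proposition} \label{prop:ratio}
Fix a real number $M_0\geq3$, and define $v_i>1$ by $v_i^{\,i+1/2}=M_0$. Then for every $m\in\Z$ we have
\[ \lim_{i\to\infty}\frac{u_{i+m+1}(v_i)}{u_{i+m}(v_i)}=M_0^4. \]
\end{proposition}

\begin{proof}
Let $y_{i,m}$ denote this ratio, which is defined once $i+m\geq0$, and let $Q=M_0^2\geq9$. As $i\to\infty$ with $m$ fixed, we have $v_i\to1$ and $v_i^{2(i+m)}\to Q$. Lemma~\ref{lem:lower-bound} therefore gives
\begin{equation} \label{eq:liminf}
\liminf_{i\to\infty}y_{i,m}\geq\frac{Q-1}{2}\geq4.
\end{equation}
At $v=v_i$ the coefficients $a_{i+m}$ and $c_{i+m}$ converge to $\frac{1}{(1+Q)^2}$ and $\frac{Q^2}{(1+Q)^2}$. Dividing the instance of \eqref{eq:three-term} with index $i+m$ by $a_{i+m}u_{i+m}$, and using \eqref{eq:liminf}, we find that
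\[ y_{i,m}=1+Q^2\left(1-\frac{1}{y_{i,m-1}}\right)+o(1). \]
Equivalently,
\[ y_{i,m}-Q^2=\frac{y_{i,m-1}-Q^2}{y_{i,m-1}}+o(1). \]
If we set $\delta_m=\limsup_{i\to\infty}|y_{i,m}-Q^2|$, then this and \eqref{eq:liminf} imply both
\[ \delta_m\leq1+\tfrac14Q^2 \qquad\text{and}\qquad \delta_m\leq\tfrac14\delta_{m-1} \]
for every $m\in\Z$. Hence $\delta_m\leq4^{-k}(1+\frac14Q^2)$ for all $k\geq0$, and so $\delta_m=0$.
\end{proof}

We can now prove the remaining theorems from the introduction.

\begin{theorem} \label{thm:classical-limit}
If $\tau<ab+cd$, then every recurrence $\alpha$ for $W^\tau_\epsilon(T_{a,b}\#T_{c,d})$ satisfies $\bar\alpha(M^{4\epsilon},M)=0$.
\end{theorem}

\begin{proof}
Take $M_0$ and $v_i$ as in Proposition~\ref{prop:ratio}. We apply Theorem~\ref{thm:second-solution} at $v=v_i^\epsilon$ and divide by $u_i(v_i)>0$ to get
\[ \sum_rp_r(v_i^\epsilon,M_0^\epsilon)\,\frac{u_{i+r}(v_i)}{u_i(v_i)}=0. \]
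Letting $i\to\infty$, Proposition~\ref{prop:ratio} gives $\sum_rp_r(1,M_0^\epsilon)M_0^{4r}=0$. This says that the Laurent polynomial $\bar\alpha(M^{4\epsilon},M)$ vanishes at $M=M_0^\epsilon$ for every real $M_0\geq3$, so it is zero.
\end{proof}

\begin{theorem} \label{thm:spurious}
If $\tau<ab+cd$, then $L-M^{4\epsilon}$ is a spurious factor for $K=W^\tau_\epsilon(T_{a,b}\#T_{c,d})$. In particular, Conjecture~\ref{conj:aj} fails for infinitely many knots, even if multiplicities are ignored.
\end{theorem}

\begin{proof}
The polynomial $L-M^{4\epsilon}$ divides the classical limit of every recurrence for $K$ by Theorem~\ref{thm:classical-limit}, and it does not divide $A_K$ by Theorem~\ref{thm:a-polynomial}. It is thus an irreducible factor of $\bar\alpha_K$ which involves $L$ and is not a factor of $A_K$. If we fix the companion and the clasp, then distinct values of $\tau$ give knots with distinct Alexander polynomials, so there are infinitely many such $K$.
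\end{proof}

\end{document}
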